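\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\eps}{\epsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

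\title{Propagation of chaos for the Landau--Coulomb equation\\ from arbitrary initial configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study Kac's particle system for the Landau equation with the unmodified Coulomb potential. We prove that it is strongly well-posed. Started from any deterministic configuration of bounded energy whose empirical measure is weakly close to a regular density, it follows the Landau equation, with a polynomial rate and exponentially high probability. Hence every chaotic sequence of bounded energy stays chaotic, with no assumption on its entropy or Fisher information, and this holds uniformly in time when the energy converges. We also prove uniqueness for the Landau--Coulomb hierarchy. The proofs rest on a heat kernel bound that is uniform in the number of particles, and on a stability inequality that tolerates very concentrated densities.
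\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}

The velocity distribution $f_t$ of a spatially homogeneous plasma is modelled by the Landau equation with Coulomb potential,
\begin{equation}\label{eq:landau}
\partial_tf=Q(f,f),\qquad Q(g,f):=\nabla\cdot(A_g\nabla f-B_gf)=A_g:\nabla^2f+8\pi gf .
\end{equation}
Here $A_g=a*g$ and $B_g=b*g$, where for $z\in\R^3$
\[
a(z)=|z|^{-3}\big(|z|^2\Id-z\otimes z\big),\qquad b(z)=\dv a(z)=-2|z|^{-3}z .
\]
The weak form of \eqref{eq:landau} is $\frac d{dt}\int\phi f_t=\iint K_\phi(v,w)f_t(v)f_t(w)\,dv\,dw$, with
\[
K_\phi(v,w):=\tfrac12a(v-w):\big(\nabla^2\phi(v)+\nabla^2\phi(w)\big)+b(v-w)\cdot\big(\nabla\phi(v)-\nabla\phi(w)\big).
\]

Kac \cite{Kac} proposed to derive such equations from conservative Markov processes on $N$ velocities. For \eqref{eq:landau} the process is \cite{MPS,Car}
\begin{equation}\label{eq:sde}
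dV_i=\frac2{N-1}\sum_{j\ne i}b(V_i-V_j)\,dt+\sqrt{\frac2{N-1}}\sum_{j\ne i}a^{1/2}(V_i-V_j)\,dB^{ij},\qquad 1\le i\le N,
\end{equation}
where the $B^{ij}$, $i<j$, are independent Brownian motions in $\R^3$ and $B^{ji}=-B^{ij}$. A sequence of symmetric laws $F^N$ on $\R^{3N}$ is \emph{$f$-chaotic} if for each $j$ its $j$-th marginal converges weakly to $f^{\otimes j}$. Equivalently, the empirical measure converges in probability to $f$ \cite{Szn}. Propagation of chaos in Kac's sense is the statement that \emph{every} $f_0$-chaotic sequence of initial laws is $f_t$-chaotic at time $t$.

The first derivations of \eqref{eq:landau} from this model are due to Feng and Wang \cite{FW1} and to Tabary \cite{Tab}, and a rate was then obtained in \cite{FW2}. All three start from independent particles, $F_0^N=f_0^{\otimes N}$, and use the regularity of this $N$-particle density to control the singularity of $a$. No such regularity is available when the system starts from one given configuration. Moreover, weak convergence of the empirical measure says nothing about small scales. The velocities may form clusters as tight as one likes, inside which the coefficients of \eqref{eq:sde} are arbitrarily large.

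We show that none of this affects the limit. We also answer two questions left open in \cite{CG,Tab}: the well-posedness of \eqref{eq:sde}, and uniqueness for the Landau hierarchy.

\subsection{Main results}

Let $\cX_N\subset\R^{3N}$ be the set of configurations $V=(v_1,\dots,v_N)$ with pairwise distinct velocities, which is where the coefficients of \eqref{eq:sde} are defined. We write $\mu_V=\frac1N\sum_i\delta_{v_i}$ and call $\int|v|^2d\mu_V$ the energy of $V$.

\subsubsection{The particle system}

\begin{theorem}\label{thm:sde}
For all $N\ge2$ and $V^0\in\cX_N$, the system \eqref{eq:sde} has a pathwise unique strong solution $(V_t)_{t\ge0}$ starting from $V^0$. Almost surely, it never leaves $\cX_N$ and it conserves momentum and energy.
\end{theorem}

\subsubsection{Propagation of chaos}

Let $\mathcal A$ be the set of probability densities $f_0$ on $\R^3$ such that
\[
I(f_0):=\int\frac{|\nabla f_0|^2}{f_0}<\infty\qquad\text{and}\qquad\int|v|^{15}f_0<\infty .
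\]
This class contains the Coulomb data of \cite{Tab,FW2}. For $f_0\in\mathcal A$, let $f_t=S_tf_0$ be the unique solution of \eqref{eq:landau} with bounded energy in $L^1_{\rm loc}([0,\infty);L^\infty)$; see Proposition~\ref{prop:pde}. We set $\mu^N_t=\mu_{V_t}$ and metrize weak convergence by
\[
d(\mu,\nu):=\sup\Big\{\int\phi\,d(\mu-\nu):\ \|\phi\|_\infty\le1,\ \mathrm{Lip}(\phi)\le1\Big\}.
\]
The following is our main result.

\begin{theorem}\label{thm:main}
There is an absolute constant $p\ge1$ with the following property. For all $f_0\in\mathcal A$ and $T,E>0$ there exists $C$ such that, for every $N\ge2$, every $V^0\in\cX_N$ of energy at most $E$, and every $y\in(0,1]$ with $d(\mu_{V^0},f_0)\le y^p$,
\[
\P\Big(\sup_{t\le T}d(\mu^N_t,f_t)>Cy\Big)\le3\exp(-Ny^p).
\]
In particular, for a larger $C$ and every $V^0\in\cX_N$ of energy at most $E$,
\[
\E\sup_{t\le T}d(\mu^N_t,f_t)\le C\big(d(\mu_{V^0},f_0)+N^{-1/2}\big)^{1/p}.
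\]
\end{theorem}

Nothing is assumed on the distances between the initial velocities. If the energy converges as well, the time horizon can be removed. Below, $W_2$ is the quadratic Wasserstein distance.

\begin{theorem}\label{thm:uniform}
Let $f_0\in\mathcal A$ and let $V^{0,N}\in\cX_N$ satisfy $W_2(\mu_{V^{0,N}},f_0)\to0$. Then
\[
\sup_{t\ge0}\E\,W_2(\mu_t^N,f_t)\xrightarrow[N\to\infty]{}0 .
\]
\end{theorem}

In terms of laws, this is propagation of chaos in Kac's original sense.

\begin{corollary}\label{cor:kac}
Let $f_0\in\mathcal A$, and let $F_0^N$ be any $f_0$-chaotic sequence of symmetric laws on $\cX_N$ with $\sup_N\int|v_1|^2dF_0^N<\infty$. Then the laws $F^N_t$ of $V_t$ are $f_t$-chaotic for every $t\ge0$. If $\int|v_1|^2dF_0^N\to\int|v|^2f_0$, then moreover $\sup_{t\ge0}\E\,d(\mu^N_t,f_t)\to0$.
\end{corollary}

\begin{remark}
The exponent $1/p$ given by the proof is small and we do not optimize it. For independent data with Gaussian tails and bounds on the derivatives of $\log f_0$, the rate of \cite{FW2} is much better. We do not obtain a rate in Theorem~\ref{thm:uniform}.
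\end{remark}

\subsubsection{Uniqueness for the Landau hierarchy}

For a probability measure $G^j$ on $\R^{3j}$, let $I(G^j)$ be its Fisher information divided by $j$.

\begin{defi}\label{def:hier}
A solution of the Landau hierarchy on $[0,T]$ is a family $(G_t^j)_{j\ge1}$ of symmetric probability measures on $\R^{3j}$, weakly continuous in $t$, each a marginal of the next, such that
\[
\sup_{t\le T}\int|v|^2dG^1_t<\infty,\qquad\int_0^T\sup_jI(G^j_t)^{3/4}\,dt<\infty,
\]
and such that for all $\phi_1,\dots,\phi_j\in C_c^\infty(\R^3)$, in the sense of distributions in $t$,
\begin{equation}\label{eq:hier}
\frac d{dt}\int\prod_{i\le j}\phi_i(v_i)\,dG_t^j=\sum_{i\le j}\int K_{\phi_i}(v_i,v_{j+1})\prod_{l\le j,\ l\ne i}\phi_l(v_l)\,dG^{j+1}_t .
\end{equation}
\end{defi}

The solutions constructed in \cite{CG} have bounded Fisher information, so they belong to this class.

\begin{theorem}\label{thm:hier}
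Let $\pi_0$ be a probability measure on $\mathcal P(\R^3)$ concentrated on $\mathcal A$. Every solution of the Landau hierarchy with $G^j_0=\int g^{\otimes j}\pi_0(dg)$ is given by
\[
G^j_t=\int(S_tg)^{\otimes j}\,\pi_0(dg).
\]
In particular, for $f_0\in\mathcal A$ the only solution starting from $(f_0^{\otimes j})_j$ is $(f_t^{\otimes j})_j$.
\end{theorem}

\subsection{Literature review and discussion}

\textbf{On propagation of chaos.} For the Boltzmann equation with hard spheres or Maxwell molecules, Kac's program was carried out by Mischler and Mouhot \cite{MM}. Norris \cite{Nor} proved a pathwise estimate from deterministic configurations for hard spheres. For the Landau equation, Maxwell molecules and hard potentials are treated in \cite{Car,FG}, and moderately soft potentials, with a non-conservative system, in \cite{FH}.

In the Coulomb case, Tabary \cite{Tab} regularizes the potential and uses the decay of the Fisher information, discovered by Guillen and Silvestre \cite{GS} and extended to $N$ particles by Carrillo and Guo \cite{CG}. Feng and Wang work on the master equation, by duality in \cite{FW1} and by relative entropy in \cite{FW2}. We know of no earlier result for the Coulomb system from deterministic or general chaotic data.

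\medskip
\textbf{On the creation of regularity.} Since the initial law has no regularity to propagate, the dynamics has to create it. We prove that, as long as the empirical measure is not concentrated near a line, the law at a small time $t$ has a density of $L^2$ norm at most $(C/t)^{3N/4}$. This amounts to an entropy per particle of order $\log(1/t)$. The monotonicity of the $N$-particle Fisher information is not used.

The algebraic input is an inequality of Rousset \cite{Rou}, which we apply with weights. Related coercivity estimates are found in \cite{Des} for the equation and in \cite{FW2} for the particle system. We convert it into an inequality of HWI type \cite{OV}, using the transport argument of Cordero-Erausquin \cite{Cor} with a matrix weight as in Serre \cite{Ser}, and we conclude by Nash's method \cite{Nash}. Time integrals are then estimated with the Feynman--Kac formula, as is usual for hydrodynamic limits \cite{KL}.

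\medskip
\textbf{On stability.} The regularity created in this way is weak. Only a power $3/4$ of a weighted Fisher information is shown to be integrable near $t=0$, and no H-theorem holds from $t=0$. The uniqueness results of \cite{Fou,TabWS} therefore do not apply. Instead we measure only the \emph{deficit} of a rough density $g$ with respect to the solution $f$. By conservation of mass the deficit controls the $L^1$ distance, and it lives where $g$ is bounded. There, a quantitative version of the renormalization method of DiPerna and Lions \cite{DL,LBL} is available.

\medskip
\textbf{On the hierarchy.} The Coulomb hierarchy was derived in \cite{MPS,CG}, and its uniqueness is listed as open in \cite{CG,FW1,Tab}. Reducing a hierarchy to the underlying nonlinear equation is an idea that goes back to Spohn \cite{Spo}; see also \cite{ALR}. We perform this reduction with the superposition principle of Ambrosio and Trevisan \cite{AT}. It produces rough solutions of \eqref{eq:landau}, which our stability inequality identifies.

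\subsection{Notations and layout of the proof}

We write $\jap v=(1+|v|^2)^{1/2}$, $r_{ij}=|v_i-v_j|$ and $\nabla_{ij}=\nabla_{v_i}-\nabla_{v_j}$. Constants $c,C>0$ never depend on $N$, except in Section~\ref{sec:sde}. We use the weight and the weighted Fisher information
\[
\omega(v):=\jap v^{-4},\qquad J(g):=\int\omega^2\frac{|\nabla g|^2}{g}.
\]
Our mollifier is $\rho_\eps=\eps^{-3}\rho(\cdot/\eps)$, where $\rho$ is the probability density proportional to $e^{-\jap x}$. It satisfies
\begin{equation}\label{eq:rho}
|\nabla^j\rho_\eps|\le C_j\eps^{-j}\rho_\eps,\qquad\rho_\eps(x)\le e^{|x-x'|/\eps}\rho_\eps(x').
\end{equation}

Section~\ref{sec:sde} proves Theorem~\ref{thm:sde}. Section~\ref{sec:heat} contains the heat kernel bound, and Section~\ref{sec:reg} turns it into regularity of the empirical measure. Section~\ref{sec:pde} collects what we need about $f$, and Section~\ref{sec:stab} proves the stability inequality. Theorems~\ref{thm:main}, \ref{thm:uniform} and \ref{thm:hier} follow in Sections~\ref{sec:main}, \ref{sec:uniform} and \ref{sec:hier}.

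\section{The singular particle system}\label{sec:sde}

Let $Z_{ijk}=(e_k\times(v_i-v_j))\cdot\nabla_{ij}$ for $k=1,2,3$. This vector field rotates $v_i$ and $v_j$ about their midpoint, so its flow is an isometry of $\R^{3N}$ that preserves $r_{ij}$, the momentum and the energy. The generator of \eqref{eq:sde} is
\[
L=\frac1{N-1}\sum_{i<j}\nabla_{ij}\cdot\big(a(v_i-v_j)\nabla_{ij}\big)=\frac1{N-1}\sum_{i<j}\sum_kr_{ij}^{-3}Z_{ijk}^2 .
\]
It is tangent to every \emph{Boltzmann sphere} $\cS$, that is, to every level set of momentum and energy. The normal space to $\cS$ at $V$ is $\{(c+sv_i)_i:c\in\R^3,s\in\R\}$. Let $\sigma$ be the uniform probability on $\cS$. For $\psi\in C_c^\infty(\cS\cap\cX_N)$ we have $-\int\psi L\psi\,d\sigma=\cE(\psi)$, where
\[
\cE(\psi):=\int\Gamma(\psi)\,d\sigma,\qquad\Gamma(\psi):=\frac1{N-1}\sum_{i<j}r_{ij}^{-3}\,|(v_i-v_j)\times\nabla_{ij}\psi|^2 .
\]
The next lemma is a variant of an inequality in \cite{Rou}.

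\begin{lemma}\label{lem:korn}
Let $\theta_i>0$ and $v_i,\xi_i\in\R^3$. With the infimum taken over all affine lines $\ell$,
\[
\sum_{i,j}\theta_i\theta_j|(v_i-v_j)\times(\xi_i-\xi_j)|^2\ge2\Big(\inf_\ell\sum_i\theta_i\dist(v_i,\ell)^2\Big)\min_{c,s}\sum_i\theta_i|\xi_i-c-sv_i|^2 .
\]
\end{lemma}

\begin{proof}
Normalize $\sum\theta_i=1$. Let $(X,\Xi)$ equal $(v_i,\xi_i)$ with probability $\theta_i$, and let $(X',\Xi')$ be an independent copy. Both sides are unchanged if we translate the $v_i$ or subtract $c+sv_i$ from $\xi_i$. We may thus assume $\E X=\E\Xi=0$ and $\E[X\cdot\Xi]=0$, so that the minimum equals $\E|\Xi|^2$.

The left-hand side is $\E|S_1-S_2|^2$, where $S_1=X\times\Xi+X'\times\Xi'$ and $S_2=X\times\Xi'+X'\times\Xi$. The conditional expectation of $S_2$ given either copy vanishes, so $S_1$ and $S_2$ are orthogonal. Moreover
\[
\E\big[(X\times\Xi')\cdot(X'\times\Xi)\big]=|\E[X\otimes\Xi]|^2-(\E[X\cdot\Xi])^2\ge0 .
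\]
Hence the left-hand side is at least $2\E|X\times\Xi'|^2=2\E[\,|\Xi'|^2\dist(X,\R\Xi')^2]$, and we conclude by independence.
\end{proof}

In particular, $L$ is elliptic on $\cS$ at every point of $\cX_N$ whose velocities are not collinear.

\begin{proof}[Proof of Theorem~\ref{thm:sde}]
The coefficients are smooth on $\cX_N$, so there is a unique strong solution up to the exit time $\zeta$ from $\cX_N$. By It\^o's formula it stays on the sphere $\cS$ containing $V^0$. Hence $\zeta=\lim\zeta_n$, where $\zeta_n$ is the first time at which $\min r_{ij}\le1/n$. We must show that $\zeta=\infty$. For $N=2$ the distance $r_{12}$ is constant, so let $N\ge3$.

\textit{Step 1: almost every starting point.} In $L$, replace $r^{-3/2}$ by a smaller non-negative smooth function that vanishes near $0$ and equals $r^{-3/2}$ for $r\ge1/n$. The new generator $L^n$ is a sum of squares of smooth divergence-free fields on $\cS$. Its diffusion preserves $\sigma$ and has the same law as ours up to $\zeta_n$.

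Let $U=\log(n^{-2}+r_{12}^2)$. Since $Z_{12k}U=0$,
\[
|L^nU|+\Gamma(U)\le C\sum_{i\le2<k}\big(r_{ik}^{-1}r_{12}^{-2}+r_{ik}^{-2}r_{12}^{-1}\big).
\]
The right-hand side is translation invariant, homogeneous, and locally integrable on $\{\sum v_i=0\}$. It is therefore in $L^1(\sigma)$, and so is $\log r_{12}$. For the stationary $L^n$-diffusion, It\^o's formula and Doob's inequality give $\E\sup_{t\le T}|U(V_t)|\le C$, uniformly in $n$. The same holds for the other pairs, so $\P_\sigma(\zeta_n\le T)\le C/\log n$.

Thus $q(V):=\P_V(\zeta<\infty)$ vanishes $\sigma$-almost everywhere. We also obtain that \emph{$\sigma$ is invariant for \eqref{eq:sde}}, which will be used in Section~\ref{sec:uniform}.

\textit{Step 2: non-collinear starting points.} Take a small ball $D\subset\cS$ around $V^0$ on which $L$ is uniformly elliptic, and let $\tau_D$ be its exit time. The process killed at $\tau_D$ has a density. The Markov property and Step 1 give $q(V^0)\le\P(\tau_D\le t)$, which tends to $0$ as $t\to0$.

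\textit{Step 3: collinear starting points.} Let $P=v_1\times v_2+v_2\times v_3+v_3\times v_1$, which vanishes on collinear configurations. If $\{i,j,l\}=\{1,2,3\}$, then
\[
Z_{ijk}P=\pm\big(e_k\times(v_i-v_j)\big)\times(v_i+v_j-2v_l).
\]
At most one of three distinct points is the midpoint of the other two. So at a collinear point of $\cX_N$ some $Z_{ijk}P$ is non-zero, and there $|P|^2=0$, $\nabla|P|^2=0$ and $L|P|^2>0$.

By It\^o's formula for $|P|^2$, the process cannot stay collinear on a non-trivial interval $[0,t]$. Almost surely, $V_t$ is therefore non-collinear at some rational time $t<\zeta$. The Markov property and Step 2 conclude.
\end{proof}

\section{A heat kernel bound uniform in the number of particles}\label{sec:heat}

Fix $R_0\ge1$, $\kappa\in(0,1)$ and $E>0$. In this section and the next, constants depend only on these numbers, and on $R$ or $T$ where indicated. We measure the distance of a probability $\mu$ to collinearity by
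\[
\cN(\mu):=\inf_\ell\int\min\big\{1,\ \dist(v,\ell),\ (R_0-|v|)_+\big\}\,\mu(dv).
\]
Clearly $|\cN(\mu)-\cN(\nu)|\le d(\mu,\nu)$. If $\cN(\mu)\ge\kappa$, then
\begin{equation}\label{eq:nd}
\mu(B(0,R_0))\ge\kappa,\qquad\int_{B(0,R_0)}\dist(v,\ell)^2d\mu\ge\kappa^2\quad\text{for every line }\ell .
\end{equation}
Let $\bar a(z)=\jap z^{-3}(|z|^2\Id-z\otimes z)$. This kernel is bounded and Lipschitz, and $\bar a\le a$. For a unit vector $\xi$ we have $\bar a(v-w)\xi\cdot\xi=\jap{v-w}^{-3}\dist(w,v+\R\xi)^2$. So $\cN(\mu)\ge\kappa$ implies
\begin{equation}\label{eq:ell}
(a*\mu)(v)\ge(\bar a*\mu)(v)\ge c\jap v^{-3}\Id .
\end{equation}

Let $\cS$ be a Boltzmann sphere of energy at most $E$, and set
\[
\Omega:=\{V\in\cS\cap\cX_N:\ \cN(\mu_V)>\kappa\}.
\]
This is an open subset of $\cS$ on which $L$ is elliptic. We assume it is not empty. Then $N\ge3$, and the radius $r_\cS$ of $\cS$ satisfies $\kappa^2N\le r_\cS^2\le EN$. We write $\|\cdot\|$ for the norm of $L^2(\sigma)$.

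\begin{prop}\label{prop:hwi}
For $R\ge R_0$ and $\psi\in C_c^\infty(\Omega)$ with $\|\psi\|=1$,
\[
\frac1N\int\psi^2\log\psi^2\,d\sigma\le\frac{9E}{2R^2}+3\log\bigg(1+C_R\Big(1+\frac{\cE(\psi)}N\Big)^{1/2}\frac{W_2(\psi^2\sigma,\sigma)}{\sqrt N}\bigg),
\]
where $W_2$ refers to the Euclidean distance of $\R^{3N}$.
\end{prop}

\begin{proof}
\textit{Step 1: a matrix field.} Let $\theta_i=\jap{v_i/R}^{-3}$, and define a symmetric $3N\times3N$ matrix $M=M(V)$ by
\[
M\xi\cdot\xi=\min_{c,s}\sum_i\theta_i|\xi_i-c-sv_i|^2 .
\]
Then $0\le M\le\Id$, and the kernel of $M$ is the normal space to the Boltzmann sphere through $V$. Since $r_{ij}^{-3}\ge cR^{-6}\theta_i\theta_j$, Lemma~\ref{lem:korn} and \eqref{eq:nd} give, on $\Omega$,
\begin{equation}\label{eq:MGamma}
|M\nabla\psi|^2\le M\nabla\psi\cdot\nabla\psi\le C_R\,\Gamma(\psi).
\end{equation}
Let $\Theta$ be the diagonal matrix with blocks $\theta_i\Id$, and let $\bar v=\sum\theta_iv_i/\sum\theta_i$. Solving the minimization gives $M=\Theta-\sum_{k=0}^3S_k^{-1}X_k\otimes X_k$, where
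\[
X_0=(\theta_i(v_i-\bar v))_i,\quad S_0=\sum_i\theta_i|v_i-\bar v|^2,\qquad X_k=(\theta_ie_k)_i,\quad S_k=\sum_i\theta_i\quad(k=1,2,3).
\]
On $\Omega$, \eqref{eq:nd} gives $S_k\ge cN$, hence $|\bar v|\le C_R$ and $|\nabla_{v_i}\bar v|\le C_R/N$. It follows that $|X_k|+|\nabla S_k|\le C_R\sqrt N$ and that $DX_k$ has operator norm at most $C_R$. Therefore
\begin{equation}\label{eq:divM}
|\dv M|\le C_R\sqrt N\quad\text{on }\Omega .
\end{equation}
The quadratic forms $M$ and $\Theta$ agree on a subspace of codimension $4$, and $\Theta\le\Id$. By the min-max principle, the product of the $3N-4$ non-zero eigenvalues of $M$ is at least
\begin{equation}\label{eq:det}
\det\Theta=\prod_i\theta_i^3\ge\exp\Big(-\frac{9EN}{2R^2}\Big).
\end{equation}

\textit{Step 2: extension off the sphere.} The sphere $\cS$ spans an affine space $H$ of dimension $n=3N-3$. Take its centre as the origin and write $x\in H$ as $x=sV$ with $s>0$ and $V\in\cS$. Fix a smooth probability density $\vartheta$ supported in $[1,2]$ with $\int\vartheta'^2/\vartheta<\infty$. Let $G$ be the density of $sV$ under $\vartheta\otimes\sigma$, which is a multiple of $s^{1-n}\vartheta(s)$. Let $F(x)=\psi(V)^2G(x)$. Then $W_2(F,G)\le2W_2(\psi^2\sigma,\sigma)$.

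On the support of $F$, define the matrix $\tilde M(x)=M(V)|_H+\mathbf n\otimes\mathbf n$, with $\mathbf n=x/|x|$. It satisfies $0<\tilde M\le\Id$, and its determinant is bounded below by \eqref{eq:det}. As $M$ annihilates the normal directions of all Boltzmann spheres, $\dv M$ involves only tangential derivatives. Hence
\[
\dv(F\tilde M)=\frac Gs\big(2\psi M\nabla\psi+\psi^2\dv M\big)(V)+F\,\frac{\vartheta'(s)}{r_\cS\vartheta(s)}\,\mathbf n .
\]
By \eqref{eq:MGamma} and \eqref{eq:divM},
\begin{equation}\label{eq:divF}
\int\frac{|\dv(F\tilde M)|^2}F\le C_R\big(\cE(\psi)+N\big).
\end{equation}

\textit{Step 3: transport.} Let $\nabla\varphi$ be the Brenier map from $F$ to $G$, with $\varphi$ convex and Lipschitz on $H$. By McCann's theorem \cite{McC}, $F=G(\nabla\varphi)\det D^2\varphi$ holds $F$-almost everywhere, where $D^2\varphi$ is the Alexandrov Hessian. The function $G$ is radial, and $F$ and $G$ have the same radial law. Thus
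\[
\int\psi^2\log\psi^2d\sigma=\int F\log F-\int G\log G=\int F\log\det D^2\varphi .
\]
By \eqref{eq:det}, the arithmetic-geometric mean inequality and Jensen's inequality, this is at most
\[
\frac{9EN}{2R^2}+n\log\Big(\frac1n\int F\tr(\tilde MD^2\varphi)\Big).
\]
The distributional Hessian of $\varphi$ dominates $D^2\varphi$, and $\tr\tilde M\le n$. Therefore
\[
\int F\tr(\tilde MD^2\varphi)\le n-\int\dv(F\tilde M)\cdot(\nabla\varphi-x)\le n+C_R\big(\cE(\psi)+N\big)^{1/2}W_2(F,G),
\]
where we used \eqref{eq:divF}. This proves the proposition.
\end{proof}

Let $D$ be a smooth open set with compact closure in $\Omega$. Start the process from a sub-probability measure on $D$ and kill it when it leaves $D$. At time $t>0$ it has a density $\psi_t\in H^1_0(D)$ with respect to $\sigma$, of mass at most $1$, and $\partial_t\psi_t=L\psi_t$. Assuming $\psi_t\ne0$, we set $\hat\psi_t=\psi_t/\|\psi_t\|$ and $Y(t)=\frac1N\log\|\psi_t\|^2$.

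\begin{prop}\label{prop:heat}
The function $Y$ is non-increasing, and for all $R\ge R_0$ and $t>0$,
\begin{gather}
Y(t)\le\frac{9E}{2R^2}+3\log\bigg(1+C_R\big(1-Y'(t)\big)^{1/2}\frac{W_2(\hat\psi_t^2\sigma,\sigma)}{\sqrt N}\bigg),\label{eq:Y}\\
\|\psi_t\|^2\le\Big(\frac C{\min(t,1)}\Big)^{3N/2}.\label{eq:heat}
\end{gather}
The constants do not depend on $D$ or on the initial measure.
\end{prop}

\begin{proof}
We have $-Y'=2\cE(\hat\psi_t)/N$. Jensen's inequality for the probability $\hat\psi_t^2\sigma$ gives
\[
\int\hat\psi_t^2\log\hat\psi_t^2\,d\sigma\ge-2\log\int\hat\psi_t\,d\sigma\ge NY(t).
\]
Proposition~\ref{prop:hwi} extends to $H_0^1(D)$ by density, and \eqref{eq:Y} follows.

Now take $R=R_0$ and bound $W_2$ by $2\sqrt{EN}$. This yields $e^{2Y/3}\le C(1-Y')$. So $z=e^{-2Y/3}$ satisfies $z'\ge\frac23(C^{-1}-z)$, whence $z(t)\ge C^{-1}(1-e^{-2t/3})$.
\end{proof}

\section{Regularity of the empirical measure}\label{sec:reg}

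Let $\eta\in(0,1]$ satisfy $N\eta^5\ge1$. We define
\[
g_V:=\rho_\eta*\mu_V,\qquad\cU(V):=\frac1{N^2}\sum_{i\ne j}\frac{\omega(v_i)^2}{r_{ij}^{4/3}},\qquad\cV(V):=\cU(V)+J(g_V)^{3/4}.
\]
The goal of this section is the following estimate. Note that $\cV(V^0)$ may be arbitrarily large.

\begin{prop}\label{prop:apriori}
Let $V^0\in\Omega$ and let $\tau$ be the exit time from $\Omega$. For every $T>0$ there is a constant $C_*=C_*(T,E,\kappa,R_0)$ such that
\[
\P\Big(\int_0^{T\wedge\tau}\cV(V_t)\,dt>C_*\Big)\le e^{-N}.
\]
\end{prop}

We first bound $\cV$ by the Dirichlet form.

\begin{lemma}\label{lem:form}
If $\psi\in C_c^\infty(\Omega)$ and $\|\psi\|=1$, then $\int\psi^2\cV\,d\sigma\le C(1+\cE(\psi)/N)^{3/4}$.
\end{lemma}

\begin{proof}
\textit{Step 1: an integration by parts.} Write $\bar a_{ik}=\bar a(v_i-v_k)$, $\bar b_{ik}=(\dv\bar a)(v_i-v_k)$ and $\bar A=\bar a*\mu_V$. Given smooth maps $Y_1,\dots,Y_N:\cX_N\to\R^3$, let
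\[
\mathcal T:=\frac1{N^2}\sum_{i\ne k}\nabla_{ik}\cdot(\bar a_{ik}Y_i)=\frac1N\sum_i\bar A(v_i):D_{v_i}Y_i+\frac1{N^2}\sum_{i\ne k}\big(2\bar b_{ik}\cdot Y_i-\bar a_{ik}:D_{v_k}Y_i\big).
\]
The field $\bar a_{ik}Y_i\cdot\nabla_{ik}$ is a combination of the $Z_{ikl}$, which are divergence-free both on $\R^{3N}$ and on $\cS$. We may therefore integrate by parts on $\cS$. Using $\bar a\le\Id$, $\bar a\le a$ and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:ibp}
\int\psi^2\mathcal T\,d\sigma=-\frac2{N^2}\sum_{i\ne k}\int\psi\,\bar a_{ik}Y_i\cdot\nabla_{ik}\psi\,d\sigma\le C\Big(\int\psi^2\frac1N\sum_i|Y_i|^2d\sigma\Big)^{\frac12}\Big(\frac{\cE(\psi)}N\Big)^{\frac12}.
\end{equation}

\textit{Step 2: the term $\cU$.} Take $Y_i=\omega(v_i)\frac1N\sum_{j\ne i}\nabla\varphi(v_i-v_j)$ with $\varphi(z)=|z|^{2/3}$. Each $\bar a_{ik}$ is a multiple of a projection of rank two, so $\bar a_{ik}e\cdot e\le\frac12\tr\bar a_{ik}$ for unit vectors $e$. Hence
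\[
\bar a_{ik}:\nabla^2\varphi(z)=\tfrac23|z|^{-4/3}\bar a_{ik}:\Big(\Id-\tfrac43\tfrac{z\otimes z}{|z|^2}\Big)\ge\tfrac29|z|^{-4/3}\tr\bar a_{ik}.
\]
In particular $-\bar a_{ik}:D_{v_k}Y_i\ge0$. By \eqref{eq:ell} we have $\tr\bar A\ge c\,\omega$. Together with $|\nabla\omega|\le C\omega$ and Jensen's inequality, this gives
\[
\mathcal T\ge c\,\cU-\frac C{N^2}\sum_{i\ne j}\omega(v_i)r_{ij}^{-1/3}\ge c\,\cU-C\cU^{1/4},\qquad\frac1N\sum_i|Y_i|^2\le C\cU^{1/2}.
\]
By \eqref{eq:ibp}, the number $X=\int\psi^2\cU\,d\sigma$ satisfies $X\le CX^{1/4}(1+\cE(\psi)/N)^{1/2}$. Hence $X\le C(1+\cE(\psi)/N)^{2/3}$.

\textit{Step 3: the Fisher information.} Write $g=g_V$ and $q=\omega\nabla\log g$, and take $Y_i=-(\rho_\eta*q)(v_i)$. By Jensen's inequality, $\frac1N\sum_i|Y_i|^2\le\int|q|^2g=J(g)$. So the terms in $\bar b$ contribute at most $CJ(g)^{1/2}$ to $|\mathcal T|$.

The map $Y_i$ depends on $V$ through $g$ and through the evaluation point. By \eqref{eq:rho}, the part of $D_{v_k}Y_i$ due to $g$ is bounded by
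\[
\frac C{N\eta^2}\int\omega(x)\frac{\rho_\eta(x-v_i)\rho_\eta(x-v_k)}{g(x)}\,dx\le\frac C{N\eta^5}\int\omega(x)\frac{\rho_\eta(x-v_i)}{g(x)}\,dx,
\]
also when $k=i$. After averaging over $i$, these terms contribute at most $C/(N\eta^5)\le C$, because $\omega$ is integrable.

What remains of $\mathcal T$ is
\[
-\int\bar A:D(\rho_\eta*q)\,d\mu_V=\iint q(x)\cdot\bar A(v)\nabla\rho_\eta(x-v)\,\mu_V(dv)\,dx .
\]
Since $\bar A$ is Lipschitz, replacing $\bar A(v)$ by $\bar A(x)$ creates an error of at most
\[
C\iint|q(x)|\frac{|x-v|}\eta\rho_\eta(x-v)\,\mu_V(dv)\,dx\le CJ(g)^{1/2}.
\]
After the replacement the integral is $\int\omega\,\bar A\nabla g\cdot\nabla g/g$, which is at least $cJ(g)$ by \eqref{eq:ell}. Altogether $\mathcal T\ge cJ(g)-C$. Now \eqref{eq:ibp} gives $\int\psi^2J(g_V)\,d\sigma\le C(1+\cE(\psi)/N)$, and Jensen's inequality concludes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:apriori}]
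We first check that $\|\cV\|\le CN$. On the one hand, $J(g_V)\le C\eta^{-2}\le CN$. On the other hand, let $x$ be a standard Gaussian vector in the space $H$ of the proof of Proposition~\ref{prop:hwi}. By homogeneity,
\[
\E\big[(|x|/r_\cS)^{-8/3}\big]\int r_{12}^{-8/3}d\sigma=\E\big[r_{12}(x)^{-8/3}\big]=C .
\]
The first factor is at least $(r_\cS^2/(3N))^{4/3}\ge c$ by Jensen's inequality. Thus $\|\cU\|\le C$.

Let $D\ni V^0$ be a smooth open set with compact closure in $\Omega$, with exit time $\tau_D$, and let $\psi_t$ be the density of the killed process. For $\theta\ge1$, Lemma~\ref{lem:form} and Young's inequality give
\[
N\theta\int\psi^2\cV\,d\sigma-\cE(\psi)\le CN\theta^4\|\psi\|^2,\qquad\psi\in H_0^1(D).
\]
So the semigroup $P^\theta_t$ generated by $L+N\theta\cV$ with Dirichlet conditions on $D$ has norm at most $e^{CN\theta^4t}$ in $L^2$.

For $j\ge1$ put $s=2^{-j}T$, $\theta=2^{j/4}$ and $\mathcal I_j=\int_{s\wedge\tau_D}^{2s\wedge\tau_D}\cV(V_t)\,dt$. Then
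\[
e^{N\theta\mathcal I_j}=1+N\theta\int_s^{2s}\cV(V_t)\exp\Big(N\theta\int_s^t\cV(V_{t'})\,dt'\Big)\mathbf 1_{t<\tau_D}\,dt .
\]
We take expectations and use the Feynman--Kac formula, then \eqref{eq:heat}. As $\theta^4s=T$,
\[
\E e^{N\theta\mathcal I_j}=1+N\theta\int_0^s\langle\psi_s,P_t^\theta\cV\rangle_{L^2(\sigma)}dt\le1+CN^2T\Big(\frac C{\min(s,1)}\Big)^{3N/4}e^{CNT}\le e^{C_1Nj},
\]
where $C_1$ depends on $T$. By monotone convergence as $D\uparrow\Omega$, we may replace $\tau_D$ by $\tau$. Markov's inequality then gives
\[
\P\big(\mathcal I_j>(C_1+2)j2^{-j/4}\big)\le e^{-2Nj}.
\]
The intervals $[2^{-j}T,2^{1-j}T]$ cover $(0,T]$, so summing over $j$ proves the proposition.
\end{proof}

\section{The solution of the Landau equation}\label{sec:pde}

We rely on the following known results for \eqref{eq:landau}.
\begin{enumerate}
\item[(a)] A $C^1$ probability density with finite Fisher information, bounded by a Maxwellian, launches a global classical solution. It is positive and in the Schwartz class for $t>0$, and its Fisher information is non-increasing \cite[Theorem 1.2]{GS}.
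\item[(b)] For such solutions, $-\frac d{dt}I(f)\ge c\int\jap v^{-5}f|\nabla^2\log f|^2-CI(f)-C$. The constants depend only on bounds for the initial energy and entropy \cite[Theorem 1.1]{Ji}.
\item[(c)] For weak solutions satisfying the entropy inequality, moments grow at most linearly in time, with constants depending on the initial moment, energy and entropy. If a moment of order larger than $19/2$ is finite, the solution converges in $L^1$ to the Maxwellian with the same momentum and energy \cite[Lemma 8 and Theorem 2]{CDH}.
\item[(d)] For a given initial datum, there is at most one weak solution with bounded energy in $L^1([0,T];L^\infty)$ \cite[Theorem 2]{Fou}.
\end{enumerate}
For a Schwartz function $f$, set
\[
\Lambda(f):=1+5\sup_{w}\int\frac{|\nabla^2f(v)|}{|v-w|}\,dv .
\]
Since $f=-\frac1{4\pi}|\cdot|^{-1}*\Delta f$, the second expression for $Q$ in \eqref{eq:landau} gives
\begin{equation}\label{eq:Lambda}
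8\pi\|f\|_\infty\le\Lambda(f),\qquad\|Q(h,f)\|_1\le\Lambda(f)\|h\|_1\quad\text{for all }h\in L^1 .
\end{equation}

\begin{prop}\label{prop:pde}
Let $f_0\in\mathcal A$. There is a unique weak solution $f$ with bounded energy in $L^1_{\rm loc}([0,\infty);L^\infty)$. It is continuous in $L^1$, conserves momentum and energy, has bounded Fisher information, and converges in $L^1$ to a Maxwellian $\mathcal M$ with the same momentum and energy.

Moreover, for all large $\lambda$ there is a classical solution $f^\lambda$ of unit mass such that, for $t\le T$,
\[
\|f^\lambda_t-f_t\|_1\le\frac C\lambda,\qquad\|f^\lambda_t\|_\infty\le C\lambda^3,\qquad\int|v|^2f^\lambda_t\le C,\qquad\int_0^T\Lambda(f^\lambda_s)\,ds\le C,
\]
where $C$ depends only on $f_0$ and $T$.
\end{prop}

\begin{proof}
\textit{Step 1.} Multiply $f_0$ by the square of a smooth cutoff at radius $\lambda$, normalize the mass, and convolve with a Gaussian of variance $\lambda^{-2}$. The result $f_0^\lambda$ satisfies $\|f_0^\lambda\|_\infty\le C\lambda^3$ and $\|f_0^\lambda-f_0\|_1\le C/\lambda$. Its Fisher information, entropy and moment of order $15$ are bounded uniformly in $\lambda$. Let $f^\lambda$ be the solution given by (a). By (a), (b) and (c), the quantity
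\[
\mathsf K:=\int\jap v^{-5}f^\lambda|\nabla^2\log f^\lambda|^2
\]
is bounded in $L^1(0,T)$, and $\int\jap v^{15}f^\lambda$ is bounded on $[0,T]$.

\textit{Step 2.} Let $\xi=\nabla\log f^\lambda$, and let $\zeta$ be $\jap v^{-5/4}$ times a smooth cutoff at a large radius. Integrating by parts,
\[
\int\zeta^4f^\lambda|\xi|^4=-\int f^\lambda\dv(\zeta^4|\xi|^2\xi)\le C\int\zeta^4f^\lambda|\xi|^2|\nabla\xi|+C\int\zeta^3f^\lambda|\xi|^3 .
\]
Using Young's inequality and removing the cutoff, we get $\int\jap v^{-5}f^\lambda|\xi|^4\le C(1+\mathsf K)$. Hence $\int\jap v^{-5}|\nabla^2f^\lambda|^2/f^\lambda\le C(1+\mathsf K)$. By Hardy's inequality and the moment bound,
\[
\sup_w\int\frac{\jap v^5f^\lambda(v)}{|v-w|^2}\,dv\le C\int\jap v^5f^\lambda(1+|\xi|^2)\le C(1+\mathsf K)^{1/2}.
\]
The Cauchy--Schwarz inequality gives $\Lambda(f^\lambda)\le C(1+\mathsf K)^{3/4}$, so $\int_0^T\Lambda(f^\lambda_s)\,ds\le C$. The maximum principle and \eqref{eq:Lambda} give $\frac d{dt}\|f^\lambda\|_\infty\le\Lambda(f^\lambda)\|f^\lambda\|_\infty$, which proves the $L^\infty$ bound.

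\textit{Step 3.} The difference $h=f^\lambda-f^{\lambda'}$ solves $\partial_th=Q(f^{\lambda'},h)+Q(h,f^\lambda)$. The Fokker--Planck operator $Q(f^{\lambda'},\cdot)$ is dissipative in $L^1$, so $\frac d{dt}\|h\|_1\le\Lambda(f^\lambda)\|h\|_1$. Therefore $f^\lambda$ converges in $C([0,T];L^1)$ to some $f$, at rate $1/\lambda$.

By Fatou's lemma $f\in L^1([0,T];L^\infty)$. The weak formulation and the conservation laws pass to the limit. So do the bound on the Fisher information and the entropy inequality, by lower semi-continuity. We conclude with (c) and (d).
\end{proof}

By Sobolev's inequality, $f_t$ is bounded in $L^3$. As its energy is constant, most of its mass lies in a fixed ball, and little of that mass lies in a thin tube around any line. We can therefore fix $R_0$ and $\kappa$, depending only on $f_0$, such that
\begin{equation}\label{eq:kappa}
\cN(f_t)\ge4\kappa\qquad\text{for all }t\ge0 .
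\end{equation}

\section{A stability inequality against rough densities}\label{sec:stab}

Fix $f_0\in\mathcal A$ and $T>0$, and let $\lambda$ be large. We write $\Lambda_t=\Lambda(f_t^\lambda)$ and $\delta=\lambda^{-4}$. Let $\chi$ be a cutoff with $\mathbf 1_{B(0,\lambda)}\le\chi\le\mathbf 1_{B(0,2\lambda)}$ and $|\nabla^j\chi|\le C\lambda^{-j}$. Let $\beta$ be smooth and convex, with $\beta=0$ on $(-\infty,0]$, $\beta'=1$ on $[\delta,\infty)$ and $\beta''\le2/\delta$. Then
\[
s_+-\delta\le\beta(s)\le s_+,\qquad0\le s\beta'(s)-\beta(s)\le\delta .
\]
For a probability measure $g$ and a scale $\eps\le1/3$, we define
\[
u:=\rho_\eps*g,\qquad h:=f^\lambda_t-u,\qquad\Psi_t(g):=\int\chi\,\beta(h),\qquad\phi:=-\rho_\eps*(\chi\beta'(h)).
\]
Since $\int h=0$, we have $\|h\|_1=2\int h_+$. As the energy of $f^\lambda$ is bounded,
\begin{equation}\label{eq:Psi}
\Psi_t(g)\le\|h\|_1\le2\Psi_t(g)+C/\lambda .
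\end{equation}
The function $\phi$ is the first variation of $\Psi_t$ at $g$. The derivative of $\Psi_t(g)$ along the Landau flow is thus
\[
\mathcal D_t(g):=\int\chi\beta'(h)\,\partial_tf^\lambda_t+\iint K_\phi(v,w)g(v)g(w)\,dv\,dw .
\]

\begin{prop}\label{prop:stab}
There is an absolute constant $m\ge1$ such that the following holds with $\eps=\lambda^{-m}$, for $\lambda$ large. If $t\in(0,T]$ and $g$ is a probability density with $J(g)<\infty$ and $\Psi_t(g)\le\kappa/2$, then
\[
\mathcal D_t(g)\le2\Lambda_t\Psi_t(g)+\frac C\lambda\big(\Lambda_t+J(g)^{3/4}\big).
\]
The constant $C$ and the threshold for $\lambda$ depend only on $f_0$ and $T$.
\end{prop}

\begin{proof}
We leave $\eps$ free until the last step. We write $X\lesssim Y$ for $X\le C(\lambda\log\frac1\eps)^nY$ with an absolute exponent $n$. We set $\cJ=1+J(g)$ and $\mathbb B=B(0,2\lambda)$.

\textit{Step 1: the main terms.} Let
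\[
S(x)=\iint K_{\rho_\eps(x-\cdot)}(v,w)g(v)g(w)\,dv\,dw,\qquad\mathcal R=-\int\chi\beta'(h)\big(S-Q(u,u)\big).
\]
Then
\[
\mathcal D_t(g)=\int\chi\beta'(h)\big(Q(u,h)+Q(h,f^\lambda)\big)+\mathcal R .
\]
By \eqref{eq:Lambda} and \eqref{eq:Psi}, the term in $Q(h,f^\lambda)$ is at most $2\Lambda_t\Psi_t(g)+C\Lambda_t/\lambda$. For the other one, we use the chain rule
\[
\beta'(h)Q(u,h)=Q(u,\beta(h))-\beta''(h)A_u\nabla h\cdot\nabla h+8\pi u\big(h\beta'(h)-\beta(h)\big).
\]
Since $0\le\beta(h)\le f^\lambda$,
\[
\int\chi Q(u,\beta(h))=\int\beta(h)\big(A_u:\nabla^2\chi+2B_u\cdot\nabla\chi\big)\le\frac C\lambda\big(1+\|f^\lambda_t\|_\infty\big)\le\frac{C\Lambda_t}\lambda .
\]
With $\mathcal G:=\int\chi\beta''(h)A_u\nabla h\cdot\nabla h$, we obtain
\begin{equation}\label{eq:mainterms}
\mathcal D_t(g)\le2\Lambda_t\Psi_t(g)+C\Lambda_t/\lambda+(\mathcal R-\mathcal G).
\end{equation}
We will bound $\mathcal R-\mathcal G$ in two different ways.

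\textit{Step 2: preparations.} The inequalities of Sobolev and Hardy, applied to $\omega\sqrt g$, and the Cauchy--Schwarz inequality give
\begin{equation}\label{eq:Jbounds}
\|\omega^2g\|_3\le C\cJ,\qquad|\nabla A_g(v)|+|B_g(v)|\le C\jap v^8\cJ,\qquad\int\omega|\nabla g|\le\cJ^{1/2}.
\end{equation}
The functions $\beta'(h)$ and $\beta''(h)$ vanish on $\mathbb B$ outside the set
\[
\cL:=\{x\in\mathbb B:\ u(x)\le\|f^\lambda_t\|_\infty\},
\]
and on $\cL$ we have $u\le C\lambda^3$. In the integrals below, $z$ stands for $(x-v)/\eps$. Note that $\jap v\le C\lambda\jap z$ for $x\in\mathbb B$. Splitting at $|z|=4\log\frac1\eps$, we find
\begin{equation}\label{eq:ustar}
u^*(x):=\int\jap z^9\rho_\eps(x-v)g(v)\,dv\lesssim u(x)+1\lesssim1\qquad\text{on }\cL .
\end{equation}
By \eqref{eq:Psi} and Proposition~\ref{prop:pde}, $\|u-f_t\|_1\le2\kappa$ for large $\lambda$. Then \eqref{eq:kappa} and \eqref{eq:ell} give $A_u\ge c\lambda^{-3}\Id$ on $\mathbb B$. For any smooth field $\cF$, an integration by parts and Young's inequality now yield
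\begin{equation}\label{eq:flux}
-\int\chi\beta'(h)\dv\cF-\mathcal G\lesssim\|\cF\|_{L^2(\cL)}^2+\|\cF\|_{L^1(\cL)} .
\end{equation}

\textit{Step 3: a bound that is small in $\eps$.} We have $S-Q(u,u)=\dv\cF$, with
\begin{align*}
\cF(x)&=\int\big(A_g(v)-A_u(x)\big)\nabla\rho_\eps(x-v)g(v)\,dv-2\rho_\eps*(B_gg)(x)+B_u(x)u(x)\\
&=\int\rho_\eps(x-v)\Big[\big(A_g(v)-A_u(x)\big)\nabla g(v)-B_g(v)\big(g(v)-u(x)\big)\Big]dv .
\end{align*}
The second line follows by integrating by parts in $v$ and using $B_u=\rho_\eps*B_g$. For $x\in\mathbb B$, \eqref{eq:Jbounds} and $A_u=\rho_\eps*A_g$ give
\[
|A_g(v)-A_u(x)|\lesssim\eps\jap z^9\cJ,\qquad|B_g(v)|+|B_u(x)|\lesssim\jap z^8\cJ .
\]
The first expression for $\cF$ and \eqref{eq:ustar} show that $|\cF|\lesssim\cJ$ on $\cL$. In the second expression we use that, for $\xi\in\R^3$,
\[
\int_{\mathbb B}|\nabla g(x-\xi)|\,dx\lesssim\jap\xi^4\cJ^{1/2},\qquad\int_{\mathbb B}|g(x-\xi)-g(x)|\,dx\lesssim|\xi|\jap\xi^4\cJ^{1/2}.
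\]
This gives $\|\cF\|_{L^1(\mathbb B)}\lesssim\eps\cJ^{3/2}$. By \eqref{eq:flux},
\begin{equation}\label{eq:R1}
\mathcal R-\mathcal G\lesssim\eps\,\cJ^{5/2}.
\end{equation}

\textit{Step 4: a bound that is sublinear in $\cJ$.} Split $S=S_{\rm far}+S_{\rm near}$ according to whether $|v-w|>\eps$ or not. Let $a^\eps$ and $b^\eps$ be $a$ and $b$ multiplied by $\mathbf 1_{|\cdot|>\eps}$. Then $S_{\rm far}-Q(u,u)=\dv\cF'$, with
\[
\cF'(x)=\iint\Big[\big(a^\eps(v-w)-(\rho_\eps*a)(x-w)\big)\nabla\rho_\eps(x-v)-2b^\eps(v-w)\rho_\eps(x-v)\Big]g(v)g(w)\,dv\,dw+B_uu(x).
\]
Let $P(\xi)=(\eps+|\xi|)^{-2}$. The following bounds reduce by scaling to the case $\eps=1$, where they are elementary:
\[
|b^\eps|+|\rho_\eps*b|+|\nabla(\rho_\eps*a)|+\eps^{-1}|a^\eps-\rho_\eps*a|\le CP,\qquad P(\xi')\le C\jap{(\xi-\xi')/\eps}^2P(\xi).
\]
They give $|\cF'|\le Cu^*\,(P*g)$. By \eqref{eq:ustar}, the Hardy--Littlewood--Sobolev inequality, and interpolation between $L^1$ and $L^3$,
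\[
\|\cF'\|_{L^2(\cL)}^2\lesssim1+\|g\|^2_{L^{6/5}(B(0,4\lambda))}\lesssim\cJ^{1/2}.
\]
So by \eqref{eq:flux}, the far part of $\mathcal R$ exceeds $\mathcal G$ by an amount $\lesssim\cJ^{1/2}$.

We turn to the near part. For $|v-w|\le\eps$, \eqref{eq:rho} gives
\[
|K_{\rho_\eps(x-\cdot)}(v,w)|\le C\eps^{-2}\frac{\rho_\eps(x-v)}{|v-w|}.
\]
Let $\mathsf m(v)=\int_{B(v,\eps)}g$. The key point is that a region of large mass $\mathsf m(v)$ is far from $\cL$. Indeed, for $x\in\cL$, \eqref{eq:rho} gives $\rho_\eps(x-v)\mathsf m(v)\le e\,u(x)\le C\lambda^3$. Therefore
\[
\eps^{-2}\int_\cL\rho_\eps(x-v)\,dx\lesssim\mathsf m(v)^{-2/3}\,\eps^{-2}\int_{\mathbb B}\rho_\eps(x-v)^{1/3}dx\lesssim\mathsf m(v)^{-2/3}\jap v^{-11}.
\]
Let $g^\sharp$ be the Hardy--Littlewood maximal function of $\omega^2g$. Following Hedberg \cite{Hed}, we split the next integral at a radius $s$ and then optimize in $s$:
\[
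\int_{B(v,\eps)}\frac{g(w)}{|v-w|}\,dw\le\inf_{s>0}\Big(Cs^2\jap v^8g^\sharp(v)+\frac{\mathsf m(v)}s\Big)\le C\,\mathsf m(v)^{2/3}\jap v^{8/3}g^\sharp(v)^{1/3}.
\]
The powers of $\mathsf m$ cancel. By the maximal theorem, interpolation and \eqref{eq:Jbounds},
\[
\int_\cL|S_{\rm near}|\lesssim\int\omega^2g\,(g^\sharp)^{1/3}\le C\|\omega^2g\|_{4/3}^{4/3}\le C\|\omega^2g\|_3^{1/2}\le C\cJ^{1/2}.
\]
Adding the two parts,
\begin{equation}\label{eq:R2}
\mathcal R-\mathcal G\lesssim\cJ^{1/2}.
\end{equation}

\textit{Step 5: conclusion.} Taking the geometric mean of \eqref{eq:R1} and \eqref{eq:R2}, with weights $1/8$ and $7/8$, we get
\[
\mathcal R-\mathcal G\le C\Big(\lambda\log\frac1\eps\Big)^n\eps^{1/8}\cJ^{3/4}
\]
for an absolute $n$. With $\eps=\lambda^{-m}$ and $m=8(2n+1)$, the right-hand side is at most $C\cJ^{3/4}/\lambda$. We insert this in \eqref{eq:mainterms} and recall that $\Lambda_t\ge1$.
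\end{proof}

From now on $\eps=\lambda^{-m}$.

\section{Concluding the propagation of chaos}\label{sec:main}

Let $m'=9m+27$ and $\eta=\lambda^{-m'}$, and assume that $N\eta^5\ge1$. We apply It\^o's formula to
\[
\Phi_t(V):=\Psi_t(g_V),\qquad g_V=\rho_\eta*\mu_V .
\]

\begin{lemma}\label{lem:cons}
For $V\in\cX_N$ and $t\in(0,T]$,
\[
(\partial_t+L)\Phi_t(V)\le\mathcal D_t(g_V)+\frac C\lambda\big(1+\cU(V)\big),\qquad\Gamma(\Phi_t)\le\frac C{N\eps^4}.
\]
\end{lemma}

\begin{proof}
\textit{Step 1.} Let $\phi$ be the function associated with $g_V$ in Section~\ref{sec:stab}, and let $\phi_\eta=\rho_\eta*\phi$. For $j\le3$, the $j$-th derivatives of both are bounded by $C\eps^{-j}\min(1,\lambda^8\omega^2)$. We have $\nabla_{v_i}\Phi_t=\frac1N\nabla\phi_\eta(v_i)$. Since $r^{-1}\min(r,1)^2\le1$, the bound on $\Gamma(\Phi_t)$ follows. Moreover
\[
L\Phi_t=\frac1{N(N-1)}\sum_{i\ne j}K_{\phi_\eta}(v_i,v_j)+\int\chi\beta''(h)\,\Gamma\big(\rho_\eps*g_V(x)\big)\,dx .
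\]
The last term is at most $C\lambda^3\delta^{-1}\eps^{-10}/N\le C/\lambda$. It remains to compare the sum with
\[
\iint K_\phi\,g_Vg_V=\frac1{N^2}\sum_{i,j}\tilde K(v_i,v_j),\qquad\tilde K:=K_\phi*(\rho_\eta\otimes\rho_\eta).
\]

\textit{Step 2.} Let $\Xi=\lambda^8\eps^{-3}$. For $X=(v,w)$, write $r=|v-w|$ and $q(X)=1+\omega(v)^2r^{-4/3}$. For $j=0,1$ we have $|\nabla^jK_\phi|\le C\Xi\,\omega(v)^2r^{-1-j}$ when $r\le1$, and $|\nabla^jK_\phi|\le C\Xi$ when $r\ge1$. It follows that
\[
|K_\phi(X)-K_\phi(X')|\le C\Xi\,|X-X'|^{1/3}\big(q(X)+q(X')\big).
\]
Indeed, if $|X-X'|\le\frac14\min(r,1)$ we use the gradient bound. Otherwise we use $|K_\phi|\le C\Xi\,q\min(r,1)^{1/3}$ at both points.

Both $\tilde K(X)$ and $K_{\phi_\eta}(X)=\int K_\phi(v-\xi,w-\xi)\rho_\eta(\xi)\,d\xi$ are averages of $K_\phi$ at scale $\eta$, against exponentially decaying kernels. Such averages of $q$ are bounded by $Cq(X)$, because $|\cdot|^{-4/3}$ is locally integrable and $\omega$ varies slowly. Hence
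\[
|\tilde K-K_{\phi_\eta}|\le C\Xi\,\eta^{1/3}q,\qquad|\tilde K|\le C\Xi/\eta .
\]
The second bound handles the terms $i=j$ and the difference between $N^2$ and $N(N-1)$. The total error is at most
\[
C\Xi\Big(\eta^{1/3}(1+\cU)+\frac1{N\eta}\Big)\le\frac C\lambda(1+\cU),
\]
by the choice of $m'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $p=5m'$ and $\lambda=1/y$. Since $d\le2$, we may assume that $\lambda$ is large, by enlarging $C$. We may also assume $Ny^p\ge1$, since otherwise the claimed bound exceeds $1$. This is exactly the condition $N\eta^5\ge1$.

Let $k=\rho_\eps*\rho_\eta$. By \eqref{eq:Psi} and Proposition~\ref{prop:pde}, for every $V$ and $t\le T$,
\begin{equation}\label{eq:dPhi}
d(\mu_V,f_t)\le d(\mu_V,k*\mu_V)+\|k*\mu_V-f_t\|_1\le2\Phi_t(V)+C/\lambda .
\end{equation}
At the initial time, using $\|\nabla f_0\|_1\le I(f_0)^{1/2}$,
\[
\Phi_0(V^0)\le\|f_0^\lambda-f_0\|_1+\|f_0-k*f_0\|_1+\|k*(f_0-\mu_{V^0})\|_1\le\frac C\lambda+C\eps+\frac C\eps d(\mu_{V^0},f_0)\le\frac C\lambda .
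\]

Let $\tau_*$ be the minimum of $T$ and the first time at which $\Phi_t(V_t)\ge\kappa/2$. By \eqref{eq:dPhi} and \eqref{eq:kappa}, $V_t\in\Omega$ for $t\le\tau_*$. It\^o's formula, Lemma~\ref{lem:cons} and Proposition~\ref{prop:stab} give, for $t\le\tau_*$,
\[
\Phi_t(V_t)\le\frac C\lambda+2\int_0^t\Lambda_s\Phi_s(V_s)\,ds+\frac C\lambda\int_0^t\big(\Lambda_s+\cV(V_s)\big)\,ds+\mathfrak m_t .
\]
Here $\mathfrak m$ is a continuous martingale whose quadratic variation at time $T$ is at most $C/(N\eps^4)$. By the exponential martingale inequality, and since $p>4m+2$,
\[
\P\Big(\sup_{t\le T}\mathfrak m_t>1/\lambda\Big)\le\exp(-cN\eps^4\lambda^{-2})\le\exp(-Ny^p).
\]
By Proposition~\ref{prop:apriori}, $\int_0^{\tau_*}\cV(V_s)\,ds\le C_*$ outside an event of probability at most $e^{-N}$. Outside these two events, Gr\"onwall's lemma gives $\Phi_t(V_t)\le C/\lambda$ on $[0,\tau_*]$. For large $\lambda$ this is less than $\kappa/2$, so $\tau_*=T$, and \eqref{eq:dPhi} proves the first claim.

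For the second claim, take $y^p=\min\{1,d(\mu_{V^0},f_0)+N^{-1/2}\}$. The case $y=1$ is trivial.
\end{proof}

\section{Uniformity in time}\label{sec:uniform}

Near the Maxwellian, the factor $W_2$ in \eqref{eq:Y} is small. The heat kernel bound then improves from $e^{CN}$ to $e^{\varepsilon N}$, and this confines the system for all later times.

\begin{proof}[Proof of Theorem~\ref{thm:uniform}]
Let $E$ bound the energies of the $V^{0,N}$, let $\cS$ be the sphere containing $V^{0,N}$, and fix $y>0$. We apply a uniform random permutation to $V^{0,N}$. This does not change the law of $\mu^N_t$, and it makes the law of $V_t$ symmetric.

\textit{Step 1: equilibrium.} The measure $\sigma$ is the law of an independent Gaussian sample, recentred and rescaled. The momentum and energy of $\cS$ converge to those of $\mathcal M$. So the law of large numbers gives $\int W_2(\mu_V,\mathcal M)^2d\sigma\to0$. The map $V\mapsto W_2(\mu_V,\mathcal M)$ is $N^{-1/2}$-Lipschitz. By L\'evy's concentration inequality on the sphere, there is $c_0=c_0(E)$ such that for large $N$
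\begin{equation}\label{eq:levy}
\sigma\big(W_2(\mu_V,\mathcal M)>y\big)\le2e^{-c_0Ny^2}.
\end{equation}

\textit{Step 2: reaching a neighbourhood of $\mathcal M$.} Let $0<\varepsilon\le\min(\kappa,y)$, to be chosen, and set
\[
\mathcal O=\{V\in\cS\cap\cX_N:\ W_2(\mu_V,\mathcal M)<\varepsilon\}.
\]
By \eqref{eq:kappa}, $\mathcal O\subset\Omega$. Weak convergence together with convergence of the energy implies convergence in $W_2$. So by Proposition~\ref{prop:pde} there is $T$ such that $W_2(f_t,\mathcal M)\le\varepsilon/2$ for $t\ge T$. For the same reason, Theorem~\ref{thm:main} and the conservation of energy give
\begin{equation}\label{eq:finiteT}
\sup_{t\le T+1}W_2(\mu_t^N,f_t)\to0\quad\text{in probability}.
\end{equation}
In particular, the event $\mathcal H$ that $V_t\in\mathcal O$ for all $t\in[T,T+1]$ has probability tending to $1$.

\textit{Step 3: a small density.} Let $D$ be a smooth, permutation invariant open set with compact closure in $\mathcal O$. Let $\psi_t$ be the density of $V_{T+t}$ on the event that the process stays in $D$ during $[T,T+t]$. The function $\psi_t$ is symmetric.

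Draw independent configurations from $\hat\psi_t^2\sigma$ and from $\sigma$, match their velocities optimally, and apply a common uniform permutation. This couples the two measures. With Step 1, it shows that $W_2(\hat\psi_t^2\sigma,\sigma)\le2\varepsilon\sqrt N$ for large $N$.

By \eqref{eq:heat}, $Y(1/2)\le C_2$, with $C_2$ independent of $\varepsilon$ and $T$. If $Y(1)>0$, there is $t\in[1/2,1]$ with $-Y'(t)\le2C_2$, and \eqref{eq:Y} gives
\[
Y(1)\le Y(t)\le\frac{9E}{2R^2}+6C_R(1+2C_2)^{1/2}\varepsilon .
\]
We choose $R$, and then $\varepsilon$, so that the right-hand side is at most $c_0y^2/2$. In all cases, $\|\psi_1\|\le e^{c_0Ny^2/4}$.

\textit{Step 4: later times.} Since $\sigma$ is invariant, the semigroup of \eqref{eq:sde} is a contraction of $L^2(\sigma)$. We use the Markov property at time $T+1$, the Cauchy--Schwarz inequality and \eqref{eq:levy}, and we let $D\uparrow\mathcal O$. For every $t\ge T+1$, this gives
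\[
\P\big(\mathcal H\cap\{W_2(\mu^N_t,\mathcal M)>y\}\big)\le e^{c_0Ny^2/4}\big(2e^{-c_0Ny^2}\big)^{1/2}\le2e^{-c_0Ny^2/4}.
\]
With \eqref{eq:finiteT}, we get $\sup_{t\ge0}\P(W_2(\mu_t^N,f_t)>2y)\to0$. The distance $W_2(\mu^N_t,f_t)$ is bounded by conservation of energy, and $y$ is arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kac}]
By chaos, $d(\mu_0^N,f_0)\to0$ in probability. By Markov's inequality, the energy of $V_0$ is bounded in probability. Conditioning on $V_0$ and applying Theorem~\ref{thm:main} shows that $\mu_t^N\to f_t$ in probability, which is the first claim.

If the mean energy converges to that of $f_0$, then the second moments of the one-particle marginals are uniformly integrable. So $W_2(\mu^N_0,f_0)\to0$ in probability. Theorem~\ref{thm:uniform} holds along every deterministic sequence of configurations, hence uniformly over $\{W_2(\mu_{V^0},f_0)\le\varepsilon_N\}$ whenever $\varepsilon_N\to0$. We conclude by conditioning again.
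\end{proof}

\section{Uniqueness for the hierarchy}\label{sec:hier}

We use the superposition principle in $\R^\infty$ of \cite[Theorem 7.1]{AT}, which reads as follows. Let $(\nu_t)_{t\le T}$ be a weakly continuous family of probability measures on $\R^\infty$. Suppose it solves the continuity equation, tested against smooth cylindrical functions, for a Borel field $(c^n)_n$ with $\int_0^T\int|c^n|\,d\nu_t\,dt<\infty$ for each $n$. Then the $\nu_t$ are the time marginals of a probability measure on $C([0,T];\R^\infty)$ concentrated on integral curves of that field.

\begin{proof}[Proof of Theorem~\ref{thm:hier}]
\textit{Step 1: decomposition into paths.} By the Hewitt--Savage theorem, $G_t^j=\int g^{\otimes j}\pi_t(dg)$ for a unique, weakly continuous family $\pi_t\in\mathcal P(\mathcal P(\R^3))$. Since the energy is finite, \cite[Theorem 5.7]{HM} gives $\int I\,d\pi_t=\sup_jI(G_t^j)$. By Jensen's inequality,
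\begin{equation}\label{eq:meanI}
\int_0^T\!\!\int I(g)^{3/4}\,\pi_t(dg)\,dt<\infty .
\end{equation}
Let $\mathcal B_\phi(g)=\iint K_\phi\,gg$. We have $|K_\phi(v,w)|\le C\|\nabla^2\phi\|_\infty/|v-w|$, so Hardy's inequality gives
\begin{equation}\label{eq:B}
|\mathcal B_\phi(g)|\le C\|\nabla^2\phi\|_\infty\,I(g)^{1/2}.
\end{equation}
Choose a sequence $(\phi_n)\subset C_c^\infty$ dense in $C_0^2(\R^3)$. The map $\iota(g)=(\int\phi_n\,dg)_n$ embeds the compact space of sub-probability measures, with the vague topology, into $\R^\infty$.

Equation \eqref{eq:hier} says that $\iota_\#\pi_t$ solves the continuity equation with field $c^n(\iota(g))=\mathcal B_{\phi_n}(g)$, when tested against polynomials. Each coordinate is bounded, so the same holds for all smooth cylindrical test functions. The field is integrable by \eqref{eq:meanI} and \eqref{eq:B}.

The superposition principle thus yields a random, vaguely continuous path $(g_t)_{t\le T}$ of sub-probability measures such that $g_t$ has law $\pi_t$. Almost surely, $g_0\in\mathcal A$ and $\int_0^TI(g_t)^{3/4}dt<\infty$. Moreover, by density and \eqref{eq:B},
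\begin{equation}\label{eq:weak}
\int\phi\,dg_t=\int\phi\,dg_0+\int_0^t\mathcal B_\phi(g_s)\,ds\qquad\text{for all }\phi\in C_0^2(\R^3),\ t\le T .
\end{equation}
Taking for $\phi$ a cutoff at a large radius shows that every $g_t$ has unit mass.

\textit{Step 2: identification of each path.} Fix such a path, and apply Section~\ref{sec:stab} with $f_0=g_0$. Testing \eqref{eq:weak} with $\rho_\eps(x-\cdot)$ shows that $t\mapsto\Psi_t(g_t)$ is absolutely continuous, with derivative $\mathcal D_t(g_t)$. Also $\Psi_0(g_0)\le C/\lambda$ and $J\le I$.

By Proposition~\ref{prop:stab} and Gr\"onwall's lemma, $\Psi_t(g_t)\le C/\lambda$ until this quantity reaches $\kappa/2$. The constant depends on the path but not on $\lambda$. For large $\lambda$ the bound therefore holds on all of $[0,T]$. As in \eqref{eq:dPhi}, we get $d(g_t,S_tg_0)\le C/\lambda$, and we let $\lambda\to\infty$.

Hence $g_t=S_tg_0$ almost surely, and $G_t^j=\E[g_t^{\otimes j}]=\int(S_tg)^{\otimes j}\pi_0(dg)$. Finally, $(f_t^{\otimes j})_j$ is a solution in the sense of Definition~\ref{def:hier} by Proposition~\ref{prop:pde}.
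\end{proof}

\end{document}
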